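\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Bal}{\operatorname{Bal}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
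\numberwithin{equation}{section}

\begin{document}

\title[Large gap probabilities at every temperature]{Large gap probabilities of two-dimensional Coulomb gases \\ at every temperature and a transition at $\beta=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Coulomb gases of $n$ particles in the plane or on the sphere at an arbitrary inverse temperature $\beta>0$. We determine, up to a factor $e^{o(n)}$, the probability that an analytic Jordan domain in the bulk contains no particles. If the equilibrium density is constant near the gap, we show that this probability equals
$$
\exp\Big(A_1n^2+A_2\,n\log n+A_3n+A_4\sqrt n\,(\log n)^{3/2}+\OO(\sqrt n\log n)\Big),
$$
where $A_4$ is an explicit multiple of $(\beta-4)_+^{3/2}$. In particular, the form of the expansion known for $\beta=2$ fails for every $\beta>4$. The new term comes from a depleted layer of width of order $\sqrt{\log n/n}$ around the gap. We prove for general potentials that this layer is present if and only if $\beta>4$, and we find its exact width.
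\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Coulomb gases in the plane and on the sphere}

Fix $\beta>0$ and set
$$
\gamma:=2-\frac\beta2 .
$$
We study the two-dimensional Coulomb gas, or one-component plasma,
\begin{equation}\label{Gibbs}
d\mathbf P_n(\boldsymbol z)=\frac1{Z_n}\prod_{j<k}|z_j-z_k|^\beta\prod_{j=1}^n e^{-\frac{\beta n}{2}Q(z_j)-V(z_j)}\,dA(z_j),\qquad dA(z)=\frac{d^2z}{\pi},
\end{equation}
in either of the following settings.
\begin{itemize}
\item \textbf{(Confining potential)} $Q\in C^2(\C)$, $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$, and $V=0$.
\item \textbf{(Sphere with point charges)} For fixed $\alpha,\alpha'\ge0$,
$$
Q(z)=\log(1+|z|^2),\qquad V(z)=\Big(\gamma+\frac\beta2(\alpha+\alpha')\Big)Q(z)-\beta\alpha'\log|z| .
$$
This is the stereographic image of the gas on the sphere with charges $\alpha$ and $\alpha'$ at the poles. For $\beta=2$ it is the complex induced spherical ensemble studied by Byun and Park \cite{BP24}.
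\end{itemize}
Let $\Delta$ be the usual Laplacian, $\rho=\Delta Q/4$ and $g=-\log|\cdot|$. The equilibrium measure is $d\sigma=\rho\ind_S\,dA$, where $S$ is the droplet. The function $Q+2g*\sigma$ equals a constant $c_Q$ on $S$ and is at least $c_Q$ elsewhere \cite{ST97,HM13}. For the sphere, $S=\C$.

Throughout, $U$ is a bounded Jordan domain with real-analytic boundary such that $\overline U$ lies in the interior of $S$, and $\rho$ is positive and real-analytic near $\overline U$. No symmetry is assumed.

\subsection{Main results: large gap probabilities}

Our subject is the behaviour as $n\to\infty$ of
$$
\PPP_n(U):=\mathbf P_n\big[z_j\notin U\text{ for all }j\big].
$$
The shape of the gap enters through the functions $\tau$ and $\lambda$ defined by
\begin{equation}\label{tau}
\Delta\tau=-2\rho\ \text{ in }U,\qquad \tau=0\ \text{ on }\partial U,\qquad \lambda=\frac1{2\pi}|\nabla\tau|\ \text{ on }\partial U .
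\end{equation}
Thus $\lambda\,|dz|$ is the balayage of $\sigma|_U$ onto $\partial U$. The density $\lambda$ is real-analytic, and it is positive by Hopf's lemma. We also need two constants that depend only on $\beta$. They are the free energies per particle in the bulk and at a hard wall.

\begin{prop}[\textbf{Bulk and wall constants}]\label{Prop_constants}
There are real numbers $\mathsf f=\mathsf f(\beta)$ and $\mathsf w=\mathsf w(\beta)$ such that, as $n\to\infty$,
\begin{align}
\log\frac1{n!}\int_{\C^n}\prod_{j<k}|z_j-z_k|^\beta\prod_j e^{-\frac\beta2|z_j|^2}dA(z_j)&=\beta n^2\Big(\frac{\log n}4-\frac38\Big)-\mathsf f\,n+\OO(\sqrt n\log n),\label{def f}\\
\log\frac1{n!}\int_{\D^n}\prod_{j<k}|z_j-z_k|^\beta\prod_j dA(z_j)&=-\gamma\,n\log n-\mathsf w\,n+\OO((\log n)^7).\label{def w}
\end{align}
\end{prop}

For $\beta=2$ the two normalised integrals are $\prod_{k<n}k!$ and $1/n!$. Hence $\mathsf f(2)=-\frac12\log(2\pi)$ and $\mathsf w(2)=-1$.

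\begin{thm}[\textbf{Large gap probabilities for general potentials}]\label{Thm_general}
Let $\beta>0$. As $n\to\infty$,
$$
\log\PPP_n(U)=A_1n^2+A_2\,n\log n+A_3n+\OO(n^{3/4}\log n),
$$
where
\begin{align*}
A_1&=-\frac\beta2\int_U\tau\,d\sigma,\qquad A_2=\Big(\frac\beta4-1\Big)\sigma(U),\\
A_3&=(\mathsf f-\mathsf w)\,\sigma(U)+\int_U\Big(\frac\gamma2\log\rho+V\Big)d\sigma-\int_{\partial U}\Big(\gamma\log(2\pi\lambda)+V\Big)\lambda\,|dz| .
\end{align*}
\end{thm}

When $\rho$ is constant, as for the Ginibre and elliptic Ginibre potentials, the expansion can be continued to within a logarithm of the perimeter order $\sqrt n$. A new term then appears.

\begin{thm}[\textbf{The transition at $\beta=4$}]\label{Thm_flat}
Let $\beta>0$ and suppose that $\rho$ is constant near $\overline U$. As $n\to\infty$,
$$
\log\PPP_n(U)=A_1n^2+A_2\,n\log n+A_3n+A_4\sqrt n\,(\log n)^{3/2}+\OO(\sqrt n\log n),
$$
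where $A_1,A_2,A_3$ are as above and
\begin{equation}\label{A4}
A_4=\frac{(\beta-4)_+^{3/2}}{12\pi\sqrt\beta}\int_{\partial U}\sqrt\rho\,|dz| .
\end{equation}
\end{thm}

For instance, if $Q=|z|^2$ and $U$ is a disc of radius $r$, the four coefficients are
$$
-\frac{\beta r^4}8,\qquad\Big(\frac\beta4-1\Big)r^2,\qquad r^2(\mathsf f-\mathsf w-\gamma\log r),\qquad\frac{r(\beta-4)_+^{3/2}}{6\sqrt\beta}.
$$
The transition is visible in the conditioned gas for all the potentials considered here. For $z$ near $\partial U$, let $p(z)$ be the nearest point of $\partial U$.

\begin{thm}[\textbf{The depleted layer}]\label{Thm_layer}
Let $\beta>0$ and $a_\beta=\sqrt{(1/4-1/\beta)_+}$. Let $\E^U$ denote expectation for \eqref{Gibbs} conditioned on $U$ being empty. For every smooth $\chi$ with compact support in $\partial U\times(0,\infty)$,
$$
\E^U\bigg|\frac1{\sqrt{n\log n}}\sum_{j=1}^n\chi\Big(p(z_j),\sqrt{\tfrac n{\log n}}\dist(z_j,U)\Big)-\frac1\pi\int_{\partial U}\int_{a_\beta/\sqrt{\rho(p)}}^\infty\chi(p,a)\,\rho(p)\,da\,|dp|\bigg|=\OO\big((\log n)^{-1/4}\big).
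$$
\end{thm}

Thus, on the scale $\sqrt{\log n/n}$, the bulk reaches the wall when $\beta\le4$. When $\beta>4$, the bulk is separated from the particles on the wall by a layer of vanishing density and of width $a_\beta\sqrt{\log n/(n\rho)}$.

\begin{rem}[Origin of the transition]
A particle whose neighbours are at distance $\ell$ has free energy about $\gamma\log(1/\ell)$. Here $\ell\asymp n^{-1/2}$ in the bulk and $\ell\asymp n^{-1}$ on the wall. For $\beta>4$, the gas therefore gains $(\beta/4-1)\log n$ for each particle that it moves to the wall. Emptying a layer of width $d/\sqrt n$ yields a gain linear in $d$ at an electrostatic cost cubic in $d$, and optimising gives \eqref{A4}. Note that the Pfaffian ensemble of \cite{BP24} is not the case $\beta=4$ of \eqref{Gibbs}.
\end{rem}

\begin{rem}[Consistency and scope]
For the sphere with $\beta=2$, $U=\D(0,r)$ and $x=r^2/(1+r^2)$, Theorem~\ref{Thm_general} gives $A_1=\frac12(x-\log(1+r^2))$, $A_2=-x/2$ and
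$$
A_3=x\big(1+\alpha+\alpha'-\tfrac12\log(2\pi)-\log r\big)-\alpha\log(1+r^2),
$$
in agreement with \cite[Theorem 1.1]{BP24}. We do not evaluate $\mathsf f$ and $\mathsf w$ for $\beta\ne2$, and we do not obtain the terms of order $\sqrt n$ and below. For non-constant $\rho$, the wall still contributes the term \eqref{A4}, but it is smaller than our error in the bulk.
\end{rem}

\subsection{Related works}

\subsubsection{Large gap probabilities for integrable ensembles}
For a disc in the complex Ginibre ensemble, four terms were found by Forrester \cite{Fo92}. Charlier \cite{Ch24} reached the constant term for Mittag-Leffler ensembles, and Byun and Park \cite{BP24} did so for spherical ensembles. For a disc, these expansions read
\begin{equation}\label{beta2}
\exp\big(c_1n^2+c_2n\log n+c_3n+c_4\sqrt n+c_5\log n+c_6+o(1)\big).
\end{equation}
General radial potentials were then treated by Allard, Forrester, Lahiry and Shen \cite{AFLS25} and by Noda \cite{No26}. All these works start from a product formula that requires both integrability and radial symmetry. The formula $c_2=-\sigma(U)/2$ was conjectured for radial potentials in \cite{BP24}, and Theorem~\ref{Thm_general} gives its counterpart for every $\beta$ without symmetry. Theorem~\ref{Thm_flat} shows that \eqref{beta2} itself does not persist for $\beta>4$. For local statistics at a non-circular wall with $\beta=2$, see \cite{CW25}.

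\subsubsection{General temperature}
Large charge fluctuations at general $\beta$ were analysed by physical arguments in \cite{JLM93}. The coefficient $A_1$ is due to Adhikari and Reddy \cite{AR17}, Adhikari \cite{Ad18} and Charlier \cite{Ch23}, with error $o(n^2)$ and, in \cite{Ch23}, for much more general gaps than ours.

Without a wall, the free energy was expanded to order $n$ by Lebl\'e and Serfaty \cite{LS17}, with quantitative errors in \cite{BBNY19,AS21}. In particular, the existence of $\mathsf f$ is known. That theory concerns equilibrium measures with bounded density, whereas here a positive fraction of the mass lies on a curve.

\subsubsection{Charged walls and forbidden regions}
The integral in \eqref{def w} describes counter-ions at a charged line. \v Samaj and Trizac \cite{SaT11} studied this model at $\beta=2,4,6$ and observed that the decay of the density departs from the mean-field law at strong coupling. Lemma~\ref{Lem_dipole} below is a rigorous estimate in this direction. A forbidden region of macroscopic size surrounds a hole in the zero set of the Gaussian entire function \cite{GN19}. Coulomb gases have no such region \cite{AR17,Ch23}, but Theorem~\ref{Thm_layer} shows that a mesoscopic analogue exists for $\beta>4$.

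\subsection*{Organisation of the paper}
Section~\ref{Sec_outline} describes the strategy and collects the basic tools. Section~\ref{Sec_bulk} treats the bulk and proves \eqref{def f}. Section~\ref{Sec_wall} treats the wall and proves \eqref{def w}. The three theorems are proved in Section~\ref{Sec_gap}.

\section{Outline of proofs}\label{Sec_outline}

We compare the conditioned and unconditioned gases by cutting and pasting Gibbs measures. The argument has four ingredients.
\begin{itemize}
\item The electric potential of each gas is $\OO(\log n)$ everywhere (Lemma~\ref{Lem_tame}). The proof uses weighted polynomial estimates in the spirit of \cite{AmR23}. See \cite{LLZ24} for the sharp size of the maximum without a wall.
\item A piece of the gas can be made neutral by taking the minimum of its potential and a barrier (Lemma~\ref{Lem_cut}). This creates a diffuse ``fluid'', which is later rounded to points (Lemma~\ref{Lem_round}). The procedure replaces the screening of \cite{LS17,AS21}. A boundary layer of fluid was used for a related purpose in \cite{LLS19}.
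\item A conformal map reduces the particles on the wall to the gas in \eqref{def w}. The key estimate bounds the dipole moment of this gas (Lemma~\ref{Lem_dipole}), and it is here that $\beta=4$ appears. It rests on a local form of the transport method of \cite{LS18}.
\item The number of particles on the wall is optimised by completing a square.
\end{itemize}

\subsection*{Notation}
We write
$$
R=\sqrt n,\qquad L=\log n,
$$
and take $n$ large. The constants $c,C>0$ do not depend on $n$ and may change from line to line. The mass of a positive measure $\mu$ is $|\mu|$. For a set $B$, we put $|B|=\int_BdA$, write $B^r$ for its $r$-neighbourhood, and let $B_r=\{z:\dist(z,B^c)>r\}$. We also put $\EE_B(u)=\frac1{4\pi}\int_B|\nabla u|^2\,d^2z$ and $\EE=\EE_\C$.

A configuration is identified with $X=\sum_j\delta_{z_j}$. A \emph{charge} is a signed measure $\xi=X+\mu$ of total mass zero, where $|X|\le n^C$ and the variation of $\mu$ in any disc of radius $r$ is at most $n^Cr$. Our measures have compact support, apart from the spherical background. The energy is
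$$
H(\xi)=\frac12\iint_{z\ne w}g(z-w)\,d\xi(z)\,d\xi(w).
$$
Let $\theta_r$ be the dilates of a smooth radial probability density, with $\supp\theta_r\subset\D(0,r)$. Put $\xi^r=X*\theta_r+\mu$ and $u^r=g*\xi^r$. By Newton's theorem, the radial kernels $\jmath_r=g-g*\theta_r$ and $k_r=g-g*\theta_r*\theta_r$ are non-negative and are supported in $\D(0,r)$ and $\D(0,2r)$ respectively. Expanding $H(\xi^r)=\EE(u^r)$ gives
\begin{equation}\label{smear}
H(\xi)=\EE(u^r)+\frac12\sum_{i\ne j}k_r(z_i-z_j)+\sum_j\jmath_r*\mu(z_j)-c_r|X|,\qquad c_r=\frac12\log\frac1r+c_1 .
\end{equation}
The same computation gives Onsager's inequality. If $\mu_1,\mu_2,\nu\ge0$ and $\nu\le C\,dA$ within distance $1$ of $\supp\mu_1$, then
\begin{equation}\label{Onsager}
H(\mu_1*\theta_1+\mu_2-\nu)\le H(\mu_1+\mu_2-\nu)-\frac12\iint_{z\neq w}k_1(z-w)\,d\mu_1\,d\mu_1+C|\mu_1| .
\end{equation}
To \emph{smear} $\mu_1$ means to replace it by $\mu_1*\theta_1$.

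Let $\mm$ be a reference measure, by default $dA$. If a random configuration $X$ has density $\mathsf p$ with respect to $\sum_k\mm^{\otimes k}/k!$, we set $\Ent(X)=\E\log \mathsf p(X)$. Joint and conditional entropies are defined in the same way. Jensen's inequality gives
\begin{equation}\label{entropy}
\Ent(X)\ge\Ent(X|_B)+\Ent(X|_{B^c}),\qquad\Ent(X|_B)\ge-\E\int_B\chi\,dX-\int_Be^{-\chi}\,d\mm .
\end{equation}
The first inequality is an equality if the two parts are independent. The \emph{cost} of a random charge $\xi=X+\mu$ is
$$
\FF(\xi)=\beta\,\E H(\xi)+\Ent(X).
$$
For $\mm=dA$,
\begin{equation}\label{dilation}
\text{a dilation by }a\text{ changes the cost by }-\gamma\,\E|X|\log a .
\end{equation}
For a background $\nu\geq 0$ of integer mass $N$, the Gibbs variational principle reads
\begin{equation}\label{variational}
F(\nu,\mm):=-\log\frac1{N!}\int e^{-\beta H(X-\nu)}\,d\mm^{\otimes N}=\min_{X:\,|X|=N}\FF(X-\nu).
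\end{equation}
The Gibbs measure conditioned on an event of probability at least $1/2$ has cost at most $F(\nu,\mm)+1$.

\subsection*{Tame charges}
We call a charge \emph{tame} if its points are $n^{-C}$-separated and $\|u^\eps\|_\infty\le CL$, where $\eps$ is a sufficiently large fixed negative power of $n$. Increasing this power changes only the constant in the bound. For a tame charge, \eqref{smear} and Green's formula give
\begin{equation}\label{tame}
H(\xi)=\EE(u^\eps)-c_\eps|X|+\OO(1),\qquad\Big|\int\chi\,d\xi\Big|\le CL\|\Delta\chi\|_{1}+1,
\end{equation}
for compactly supported $\chi$ with $|\nabla\chi|\le n^C$. In particular, if $\xi=\mu_+-\nu$ with $\mu_+\ge0$, if $r\geq c$, and if $\nu\le C\,dA$ on $B^r$, then
\begin{equation}\label{count}
\mu_+(B)\le C(1+L/r^2)\,|B^r| .
\end{equation}
Smearing some of the points preserves tameness, provided that $\nu\le C\,dA$ within distance $2$ of them. Indeed, the new potential is at most $u^\eps$, and where it differs from $u^\eps$ it is at least $u^\eps*\theta_1-C$.

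\begin{lem}[\textbf{Gibbs measures are tame}]\label{Lem_tame}
Let $|\nu|=N\le n^C$ and $\widetilde\mm=(1+|z|^2)^{-\beta/2}\mm$. Suppose that every spherical disc $B$ of radius $r\le1$ satisfies $\nu(B)\le n^Cr$ and $\widetilde\mm(B)\le n^Cr^2$, and also $\widetilde\mm(B)\ge(r/n)^C$ if it is centred on $\supp\nu$. Then, under the Gibbs measure of $(\nu,\mm)$, each point has conditional density at most $n^{C'}$ with respect to spherical area, given the others. Moreover, $X-\nu$ is tame with probability at least $1-n^{-2}$.
\end{lem}

\begin{proof}
Let $[z,w]\le1$ be the chordal distance and put $q_i(z)=\int\log[z,w]\,d(X-\delta_{z_i}-\nu)(w)$. Given the other points, the law of $z_i$ is proportional to $e^{\beta q_i}\widetilde\mm$. The function $q_i$ is subharmonic on the sphere off $\supp\nu$, so its maximum $q_i^*$ is attained on $\supp\nu$.

Rotate a maximum point to the origin. By the assumption on $\nu$, we have $q_i=\log|P|+\OO(1)$ on a disc of radius $n^{-C}$, for a polynomial $P$. Thus $|P|\le C|P(0)|$ there, and Cauchy's estimate gives $|P|\ge|P(0)|/2$ on a proportionally smaller disc. Hence $\int e^{\beta q_i}d\widetilde\mm\ge n^{-C}e^{\beta q_i^*}$, and the conditional density is at most $n^Ce^{\beta(q_i-q_i^*)}$.

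It follows that, with probability at least $1-n^{-2}$, the points are $n^{-C}$-separated, $|z_i|\le n^C$, and $q_i(z_i)\ge q_i^*-CL$ for all $i$. The function $u^\eps$ is subharmonic on the sphere off the discs $\D(z_i,\eps)$, so it attains its maximum on the closure of one of them. For this $i$, write $g*(X-\nu)=K-q_i-\log[\cdot,z_i]$ with a constant $K$. Since $g*\nu$ oscillates by at most $1$ on discs of radius $\eps$, we obtain $u^\eps\ge K-q_i^*-1$ everywhere. On $\D(z_i,\eps)$ we have $u^\eps\le K-q_i(z_i)+CL$. So $u^\eps$ has oscillation $\OO(L)$, and it vanishes at infinity.
\end{proof}

All the Gibbs measures below satisfy these hypotheses. A \emph{tame Gibbs configuration} is one conditioned on tameness and on having no point within $n^{-C}$ of the origin.

We now dilate the plane by $R$. Let $\nu_0$ and $\lambda_R$ be the images of $n\sigma$ and $n\lambda|dz|$, and put
$$
\nu_1=\nu_0|_{(RU)^c}+\lambda_R,\qquad M=|\lambda_R|=n\sigma(U).
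$$
Let $\chi_0$ be a smooth cutoff equal to $1$ on a disc containing $\overline U$ and $0$. Set
$$
d\mm_0(z)=\exp\Big(-\Big[\frac{\beta n}2(Q+2g*\sigma-c_Q)+(1-\chi_0)V\Big](z/R)\Big)\,dA(z),\qquad\mm_1=\mm_0|_{(RU)^c}.
$$
Then $\mm_0=dA$ within distance $cR$ of $RU$. Let $F_i=F(\nu_i,\mm_i)$ for $i=0,1$.

\begin{lem}[\textbf{The gap probability as a difference of free energies}]\label{Lem_finite}
We have
$$
\log\PPP_n(U)=A_1n^2+n\Big(\int_UV\,d\sigma-\int_{\partial U}V\lambda\,|dz|\Big)+F_0-F_1+\OO(L).
$$
Moreover, a tame Gibbs configuration $X$ of the dilated gas \eqref{Gibbs} conditioned on the gap satisfies $\FF(X-\nu_1)\le F_1+CL$, the entropy being relative to $\mm_1$.
\end{lem}

\begin{proof}
Let $V_0=(\chi_0V)(\cdot/R)$. The dilated gas is the Gibbs measure of $(\nu_0,e^{-V_0}\mm_0)$. The potential of $\nu_0-\nu_1$ is $n\tau(\cdot/R)$ in $RU$ and zero elsewhere. So if $X$ avoids $RU$, then
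$$
H(X-\nu_0)=H(X-\nu_1)+\frac{n^2}2\int_U\tau\,d\sigma .
$$
Therefore $\log\PPP_n(U)=A_1n^2+F(\nu_0,e^{-V_0}\mm_0)-F(\nu_1,e^{-V_0}\mm_1)$. The measure $\Delta V_0$ has bounded variation, so $\int V_0\,d(X-\nu_i)=\OO(L)$ for a tame Gibbs configuration with or without the factor $e^{-V_0}$. Using each of these as a competitor for the other in \eqref{variational} proves both assertions.
\end{proof}

The last tool turns fluid into points. For a set $B$, let $\mathcal N_k(B)$ be the number of dyadic squares of side $2^k$ that meet $B$, and put $\|B\|=\sum_{0\le k\le CL}(k+1)\mathcal N_k(B)$. This quantity is subadditive. If $B$ is the $w$-neighbourhood of a curve of length $\ell\ge w\ge1$, then $\|B\|\le C(\ell w+L^2)$.

\begin{lem}[\textbf{Rounding}]\label{Lem_round}
Let $X+\varrho-\nu$ be a random charge, where $\nu$ is deterministic, $|\nu|\le n^C$ is an integer, and $\varrho\ge0$ is supported in $\D(0,n^C)$. Suppose that $\nu\le C\,dA$ and $\mm\ge c\,dA$ within distance $1$ of $\supp\varrho$. Put $\widetilde\varrho=\varrho*\theta_1$. Let $B$ and $T\ge L$ be deterministic, with
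$$
\|B\|+X(B)+|\varrho|+L\,\widetilde\varrho(B^c)\le T .
$$
Then there is a configuration $Y$ with $|Y|=|\varrho|$ and $\E[Y\mid X,\varrho]=\widetilde\varrho$ such that
$$
\beta\,\E H(X+Y-\nu)+\Ent(X,Y)\le\FF(X+\varrho-\nu)+CT,\qquad\Ent(X+Y)\le\Ent(X,Y)+CT .
$$
In particular, $F(\nu,\mm)\le\FF(X+\varrho-\nu)+CT$. If $\widetilde\varrho(B^c)=0$, then $Y(q)\le\widetilde\varrho(q)+CL$ for every unit lattice square $q$.
\end{lem}

\begin{proof}
In each unit square, split off from $\widetilde\varrho|_B$ as many pieces of mass one as possible. In each square of side $2$, pool the four remainders and split off at most three more pieces. Continue through the dyadic scales. Finally, divide what is left, together with $\widetilde\varrho|_{B^c}$, into pieces of mass one. This gives probability measures $\varrho_j$ with sum $\widetilde\varrho$ and $\sum_j\log\operatorname{diam}\supp\varrho_j\le CT$.

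Let $Y$ consist of one independent sample from each $\varrho_j$. The bound on $Y(q)$ is then clear. Moreover,
$$
\E[H(X+Y-\nu)\mid X,\varrho]=H(X+\widetilde\varrho-\nu)-\sum_jH(\varrho_j)\le H(X+\varrho-\nu)-c\int\widetilde\varrho^{\,2}\,dA+CT .
$$
Here we used \eqref{Onsager} and the fact that $k_1\ge c$ near the origin.

The conditional density of $Y$ is a permanent, which is at most $\prod_{z\in Y}\widetilde\varrho(z)$. Hence
$$
\Ent(X,Y)-\Ent(X)\le\E\Ent(Y\mid X,\varrho)\le\E\int\widetilde\varrho\log\widetilde\varrho\,dA+CT .
$$
Since $x\log x-c\beta x^2\le Cx$, the first inequality follows.

The difference $\Ent(X+Y)-\Ent(X,Y)$ is the Shannon entropy of the choice of $Y$ inside $X+Y$. There are at most $2^{T}$ choices in $B$. There are at most $e^{CT}$ choices outside $B$, because $Y(B^c)\le T/L+4$.
\end{proof}

\section{Free energy of the bulk}\label{Sec_bulk}

\subsection{Patches}

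Let $\sqrt R\le r\le R$. An open set $A$ has \emph{size} $r$ if $\partial A$ has diameter at most $Cr$ and consists of boundedly many curves of length at most $Cr$. Let $\nu$ be a measure on $A$ whose density is bounded, and is at least $c$ within distance $CL$ of $\partial A$. A \emph{patch} for $(A,\nu)$ is a random tame charge $X+\varrho-\nu$ such that
\begin{itemize}
\item $X$ lies in $A$, and $\varrho\ge0$ is supported in $\overline A$;
\item the potential of the charge is constant on $A^c$;
\item $\varrho(A_{CL})\le Cr$ if $A$ is bounded, and $\varrho(A_{CL})=0$ otherwise.
\end{itemize}
A patch does not interact with any charge supported in $A^c$. Hence the costs of independent patches on disjoint sets add. By \eqref{count}, $X+\varrho$ has mass $\OO(rL)$ within distance $CL$ of $\partial A$. So each patch contributes $\OO(rL)$ to the quantity $T$ of Lemma~\ref{Lem_round}. In statements about all patches, the error may depend on the constants in this definition.

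\begin{lem}[\textbf{Cutting out a patch}]\label{Lem_cut}
Let $X$ be an $n^{-C}$-separated configuration in $A_{4L}$. Let $\varrho_0\ge0$ have density at most $n^C$ and vanish on $A_{5L}$. Suppose that
$$
|v|\le C_1L\quad\text{and}\quad-\Delta v=2\pi(X*\theta_\eps+\varrho_0-\nu)\quad\text{in }A .
$$
Then there is a patch $X+\varrho-\nu$ with $H(X+\varrho-\nu)\le\EE_A(v)-c_\eps|X|+CrL$.
\end{lem}

\begin{proof}
Let $\psi=2C_1L\,\ind_{A_{2L}}*\theta_L$. Then $\psi=0$ off $A_L$, $\psi=2C_1L$ on $A_{3L}$, $|\nabla\psi|\le C$ and $|\Delta\psi|\le C/L$. Define
$$
\widetilde v=\min\{v+C_1L,\psi\}\ \text{ on }A,\qquad\widetilde v=0\ \text{ on }A^c .
$$
This function vanishes off $A_L$ and equals $v+C_1L$ on $A_{3L}$. Both functions in the minimum have Laplacian at most $2\pi\nu$, and hence so does $\widetilde v$. Thus $-\Delta\widetilde v=2\pi(X*\theta_\eps+\varrho-\nu)$, with $\varrho\ge0$ supported in $\overline A\setminus A_{5L}$.

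Since $\widetilde v$ is bounded, the right-hand side has total mass zero, and $\widetilde v$ is the corresponding potential up to a constant. The growth condition on $\varrho$ holds because $\widetilde v$ is $n^C$-Lipschitz off $A_{7L/2}$. Finally, $\EE(\widetilde v)\le\EE_A(v)+\EE(\psi)\le\EE_A(v)+CrL$, and \eqref{tame} concludes the proof.
\end{proof}

Let $D_N=\D(0,\sqrt N)$. Let $Nf_N$ be the free energy $F_0$ for $Q=|z|^2$ and $N$ particles. Its background is $\ind_{D_N}dA$, and its reference measure is $e^{-\zeta}dA$ with $\zeta\asymp\dist(\cdot,D_N)^2$. A direct computation shows that the left-hand side of \eqref{def f} is $\beta n^2(\frac14\log n-\frac38)-nf_n$. We have $|f_N|\le C$: the lower bound follows from \eqref{smear} with $r=1$, and the upper bound from Lemma~\ref{Lem_round} with $X=0$.

\begin{prop}[\textbf{Cost of a patch}]\label{Prop_patch}
The limit $\mathsf f=\lim f_n$ exists, and $f_n=\mathsf f+\OO(L/R)$. If $A$ is bounded and has size $r$, then
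\begin{itemize}
\item[(i)] some patch for $(A,dA)$ has cost at most $\mathsf f|A|+CrL$;
\item[(ii)] every patch for $(A,dA)$ has cost at least $\mathsf f|A|-CrL$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $N\in[n^2,n^4]$, so that $r^2\le\sqrt N$. We first prove (i) and (ii) with $f_N$ in place of $\mathsf f$.

(i) Let $X$ be a tame Gibbs configuration with $N$ particles. Consider the signed measure $e(B)=\EE_B(u^\eps)-c_\eps X(B)$. Let $A^+$ be the union of the unit lattice squares that meet $A^3$, and let $k=\pi|A^+|$ be their number. Let $I$ be the set of $x\in\mathbb Z^2$ with $A^++x\subset D_N$, so that $\#I=\pi N(1+\OO(r/\sqrt N))$.

These translates cover each point at most $k$ times. They cover $(D_N)_{Cr}$ exactly $k$ times, and by \eqref{tame} only $\OO(r\sqrt N)$ particles lie outside this disc. Hence
$$
\sum_{x\in I}e(A^++x)\le k\big(e(\C)+CrL\sqrt N\big).
$$
For $B\subset D_N$, the number $\Ent(X|_B)+|B|$ is the relative entropy with respect to the Poisson process on $B$. Since the Poisson process is a product measure, Shearer's inequality \cite{MT10} applies and gives
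$$
\sum_{x\in I}\big(\Ent(X|_{A^++x})+|A^+|\big)\le k\big(\Ent(X|_{D_N})+N\big)\le k\big(\Ent(X)+N+C\sqrt N\big).
$$
The last step uses \eqref{entropy}. We also have $\sum_xX((A^+\setminus A)+x)\le CrN$. Averaging over $I$, we find a translate, which we again call $A$, such that
\begin{equation}\label{good translate}
\beta\,\E e(A^+)+\Ent(X|_{A^+})+\beta c_\eps\,\E X(A^+\setminus A)\le f_N|A|+CrL .
\end{equation}

Now smear the $\OO(rL)$ points in $A^1\setminus A_{4L}$. This changes $e$ only inside $A^+$, and by \eqref{Onsager} it increases the total mass of $e$ by at most $CrL$. So the new potential $v$ satisfies
$$
\EE_A(v)-c_\eps X(A_{4L})\le e(A^+)+c_\eps X(A^+\setminus A)+CrL .
$$
By \eqref{entropy}, $\Ent(X|_{A_{4L}})\le\Ent(X|_{A^+})+CrL$. Lemma~\ref{Lem_cut} and \eqref{good translate} now give (i).

(ii) Let $\xi$ be a patch on $A$, and place $\overline A$ in an open square $q$ of side $Cr$. By (i), there is a patch on $q\setminus\overline A$ of cost at most $f_N|q\setminus A|+CrL$. Pack $J=N|q|^{-1}(1+\OO(r/\sqrt N))$ translates of $q$ into $D_N$, and put independent copies of the two patches in each. Fill the rest of $D_N$, which lies within $Cr$ of its boundary, with the fluid $dA$. Lemma~\ref{Lem_round} gives
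$$
Nf_N\le J\big(\FF(\xi)+f_N|q\setminus A|+CrL\big)+Cr\sqrt N .
$$
Dividing by $J$ proves (ii).

Next take $A=D_n$. Statement (i) and Lemma~\ref{Lem_round} give $nf_n\le nf_N+CRL$. Conversely, take a tame Gibbs configuration with $n$ particles, and smear its $\OO(RL)$ points outside $A_{4L}$. By \eqref{Onsager}, \eqref{entropy} and Lemma~\ref{Lem_cut}, we obtain a patch of cost at most $nf_n+CRL$. Together with (ii), this shows that
$$
|f_n-f_N|\le CL/R\qquad\text{for all }N\in[n^2,n^4].
$$
Iterating along $n,n^2,n^4,\dots$ extends this bound to all $N\ge n^2$. Hence $f_n$ converges at the stated rate, and $f_N$ may be replaced by $\mathsf f$ in (i) and (ii).
\end{proof}

This proves \eqref{def f}.

\subsection{The unconditioned gas}

From now on, let
$$
y=\dist(\cdot,RU),\qquad\Omega=\{y>L\}.
$$
An \emph{outer patch} is a patch for $(\Omega,\nu_0|_\Omega)$, with entropy relative to $\mm_0$. We never need to compute its cost.

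\begin{prop}[\textbf{Asymptotic behaviour of $F_0$}]\label{Prop_F0}
Let $\mathsf B=n\int_U(\mathsf f+\frac\gamma2\log\rho)\,d\sigma$. Let $T=RL$ if $\rho$ is constant near $\overline U$, and $T=R^{3/2}L$ otherwise. Then $F_0\le\FF(\xi)+\mathsf B+CT$ for every outer patch $\xi$, and $F_0\ge\FF(\xi)+\mathsf B-CT$ for some outer patch $\xi$.
\end{prop}

\begin{proof}
If $\rho$ is constant, let $r=R$ and call $RU$ a \emph{cell}. Otherwise let $r=\sqrt R$, and let the cells be the open squares of a grid of mesh $r$ that are contained in $RU$.

Let $\rho_-$ and $\rho_+$ be the infimum and supremum of the density of $\nu_0$ on a cell $q$. Then $(\rho_+-\rho_-)|q|\le Cr$. Adding the same measure to the fluid and to the background does not change a charge. So a patch for $\rho_-dA$ is a patch for $\nu_0$, and a patch for $\nu_0$ is a patch for $\rho_+dA$. By \eqref{dilation}, both parts of Proposition~\ref{Prop_patch} therefore hold for $(q,\nu_0)$, with $\mathsf f|q|$ replaced by $\int_q(\mathsf f+\frac\gamma2\log\rho(\cdot/R))\,d\nu_0$. The errors sum to $\OO(T)$.

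For the upper bound, combine $\xi$ with independent patches from (i) on the cells. Fill the remaining set, which has area $\OO(T)$, with the fluid $\nu_0$, and apply Lemma~\ref{Lem_round}.

For the lower bound, take a tame Gibbs configuration. Smear all points that lie neither in $\Omega_{4L}$ nor in any $q_{4L}$. By \eqref{count}, there are $\OO(T)$ of them. Apply Lemma~\ref{Lem_cut} on $\Omega$ and on each cell. By \eqref{Onsager}, \eqref{entropy} and \eqref{tame}, the costs of the resulting patches sum to at most $F_0+CT$. It remains to use (ii) on the cells.
\end{proof}

\section{Free energy of the wall}\label{Sec_wall}

In this section we work in the unit disc with $m\asymp n$ particles. Let $\omega$ be the uniform probability measure on $\partial\D$. Let $G(z,b)=\log|(1-\overline bz)/(z-b)|$ be the Green function, and let $\omega_b=P_b\,\omega$ be the harmonic measure at $b$. Put
$$
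h(z)=\log\frac1{|z|},\qquad D(X)=\sum_jh(z_j),\qquad G_X=\sum_jG(\cdot,z_j).
$$
We call $D$ the \emph{dipole moment}. The left-hand side of \eqref{def w}, with $m$ particles, is $-W_m$, where $W_m:=F(m\omega,\ind_\D dA)$.

Consider a tame Gibbs configuration whose background lies on $\partial\D$. The function $u^\eps$ is superharmonic in $\D$ and has oscillation $\OO(L)$. So the Green potential of $X*\theta_\eps$ is $\OO(L)$. Evaluating it at $0$ and at $(1-2l)e^{i\vartheta}$ gives
\begin{equation}\label{Carleson}
D(X)\le CL,\qquad\sum_{j:\ 1-|z_j|\le l,\ |\arg z_j-\vartheta|\le l}h(z_j)\le CL\,l\qquad\Big(\frac1m\le l\le\frac14\Big).
\end{equation}

\subsection{The gas in the disc}

\begin{lem}[\textbf{Asymptotic behaviour of $W_m$}]\label{Lem_Wm}
There is a constant $\mathsf w$ such that $W_m=\gamma m\log m+\mathsf wm+\OO((\log m)^7)$.
\end{lem}

\begin{proof}
Let $a_k=W_k-\gamma k\log(k/2\pi)$. We claim that
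\begin{equation}\label{additive}
a_m=a_{m_1}+a_{m_2}+\OO(L^7)\qquad\text{if }m=m_1+m_2\text{ and }m_1,m_2\ge m/3 .
\end{equation}
Granting this, $b_m=\lim_j2^{-j}a_{2^jm}$ exists and equals $a_m+\OO(L^7)$. It satisfies $b_{m-1}+b_{m+1}=b_{2m}=2b_m$ for large $m$. So $b_m$ is proportional to $m$, which proves the lemma.

For $m/3\le k\le m$, substitute $z=e^{2\pi iw/k}$ with $w\in[0,k)\times[0,\infty)$. This gives
$$
e^{-a_k}=\frac1{k!}\int e^{-\beta H_k-\gamma D}\prod_j dA(w_j),\qquad D=\frac{2\pi}k\sum_j\im w_j .
$$
Here $H_k$ is the energy of $\xi=\sum_j\delta_{w_j}-\ind_{[0,k]}dx$ for the kernel $g_k(w)=-\log|\frac k\pi\sin\frac{\pi w}k|$.

Order the points by real part, and write $\xi$ as the sum of the dipoles $\xi_j=\delta_{w_j}-\ind_{[j-1,j]}dx$. Put $d_j=1+|w_j-j|$ and $j^*=\min\{j,k+1-j\}$. Call the configuration \emph{orderly} if
\begin{equation}\label{orderly}
m^{-C}\le\re w_j\le k-m^{-C},\qquad\sum_jd_j\le CmL^2,\qquad\sum_j\min\{1,d_j/j^*\}\le CL^3 .
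\end{equation}

\emph{Step 1: orderly configurations have additive energies.} Place two orderly configurations $\xi,\xi'$ in adjacent strips. A dipole with $d_j\le j^*/4$ is at distance at least $j^*/2$ from the other strip. For such a dipole we differentiate $g$, and otherwise we use the trivial bound $\OO(L)$. This yields
$$
\Big|\iint g(w-w')\,d\xi_i\,d\xi'_j\Big|\le CL\min\{1,d_i/i^*\}\min\{1,d'_j/j^*\}.
$$
So the two configurations interact by $\OO(L^7)$.

On $|\re w|\le k$, the function $g_k(w)-g(w)-g(w-k)-g(w+k)$ has second derivatives $\OO(k^{-2})$. Its contribution to the energy is therefore $\OO(k^{-2}(\sum d_j)^2)=\OO(L^4)$. Since $g_k-g$ vanishes at $0$, we obtain $H_k=H(\xi)+\OO(L^7)$. Also $D=\OO(L^2)$, and a concatenation of two orderly configurations is orderly with larger constants. Hence $\beta H_k+\gamma D$ is additive under concatenation up to $\OO(L^7)$.

\emph{Step 2: tame configurations are orderly.} Consider a tame Gibbs configuration with $k$ points. By \eqref{tame} and \eqref{Carleson}, there are $\OO(L)$ points in each of the sets
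$$
[x,x+1]\times[0,1],\qquad[x,x+l]\times[l,2l]\quad(1\le l\le k),\qquad\{\im w\ge k\}.
$$
Let $\chi$ be the indicator of a vertical strip, mollified horizontally on the scale $(1+(\im w)^2)^{1/2}$ and cut off at $|\im w|\asymp k$. Then $\|\Delta\chi\|_1\le CL$, and $\chi$ differs from the indicator on $\OO(L)$ of these sets. By \eqref{tame}, the number of points in any vertical strip differs from its width by $\OO(L^2)$.

Now take a strip of width at least $m/3$ that contains exactly as many points as its width. In it, $d_j\le CL^2+\im w_j$, so $\sum d_j\le CmL^2$. At most $CL(1+J/l)$ points have $j^*\asymp J\ge L^2$ and $\im w_j\asymp l\ge1$. They contribute $\OO(L)$ to $\sum_j\min\{1,\im w_j/j^*\}$. Summing over dyadic $J$ and $l$ gives the third condition in \eqref{orderly}.

\emph{Step 3: conclusion.} By Step 2 and the density bound in Lemma~\ref{Lem_tame}, the gases with $m_1$ and $m_2$ points are each orderly with probability at least $1/2$. Step 1 then gives $a_m\le a_{m_1}+a_{m_2}+CL^7$.

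For the converse, consider the gas with $m$ points. With probability at least $1/2$, it is tame and the $2m$ numbers $\re w_j$ and $\re w_j-m_1$ are $m^{-C}$-separated modulo $m$. As a function of $x$, the number of points with real part in $[x,x+m_1)$ has unit jumps and mean $m_1$. So it equals $m_1$ between some two consecutive jumps. By rotation invariance, with probability at least $m^{-C}$ the configuration is a concatenation of orderly configurations with $m_1$ and $m_2$ points. Step 1 now gives the other half of \eqref{additive}.
\end{proof}

This completes the proof of Proposition~\ref{Prop_constants}.

\subsection{The gas in a thin annulus}

Fix a constant $t_0\ge10$ and let $\mathcal A=\{0\le h\le t_0/R\}$. We allow backgrounds $\mu$ on $\partial\D$ and fields $s$ such that
\begin{equation}\label{mu s}
|\mu|=m,\qquad\Big|\frac{d\mu}{d\omega}-m\Big|\le CRL,\qquad0\le s\le C\sqrt L .
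\end{equation}
Put $W(\mu,s)=F(\mu,\ind_{\mathcal A}\,e^{\beta sRh}dA)$. The field pulls the particles away from the wall. The aim of the rest of this section is the following result.

\begin{prop}[\textbf{The wall in an external field}]\label{Prop_wall}
Uniformly under \eqref{mu s},
$$
W(\mu,0)\le W_m+CRL,\qquad W(\mu,s)\ge W_m-\gamma_+\,sR\log R-CRL .
$$
\end{prop}

Let $\xi=X-\mu$ be a charge with $X$ in $\mathcal A$, $|X|\le m$ and $0\le\mu\le Cm\omega$. Let $r=1/m$, and let $N_j\geq1$ be the number of points in $\D(z_j,20r)$. Define $\ee_\xi$ to be the image of the measure $|\nabla u^r|^2d^2z+\sum_jN_j\delta_{z_j}$ under $z\mapsto z/|z|$. Covering by squares of side $cr$ shows that $\sum_jN_j\le C(m+\sum_{i\ne j}k_r(z_i-z_j))$. Hence \eqref{smear} gives
\begin{equation}\label{e bound}
|\ee_\xi|\le C\Big(H(\xi)+\frac m2\log m+Cm\Big).
\end{equation}

\begin{lem}[\textbf{Angular transport}]\label{Lem_transport}
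Let $\Phi(ae^{i\vartheta})=ae^{i\varphi(\vartheta)}$, where $\varphi$ is a Lipschitz homeomorphism of the circle with $\frac12\le\varphi'\le2$. Suppose that $|\varphi'-1|\le\delta\le C$, where $\delta(\vartheta)\le C\delta(\vartheta')$ whenever $|\vartheta-\vartheta'|\le30/m$. Then
$$
H(\Phi_*\xi)-H(\xi)\le C\int\delta\,d\ee_\xi,\qquad\sum_j|\log\varphi'(\arg z_j)|\le C\int\delta\,d\ee_\xi .
$$
\end{lem}

\begin{proof}
The second bound is immediate. For the first, we compare the terms in \eqref{smear}. Write $\delta_j=\delta(\arg z_j)$. Near $z_j$, the map $\Phi$ changes distances by a factor $1+\OO(\delta_j)$. Since $|z||\nabla k_r|\le1$ and $|z||\nabla\jmath_r|\le1$, the two short-range sums change by $\OO(\sum\delta_jN_j)$.

The field $E=-(D\Phi\,\nabla u^r/\det D\Phi)\circ\Phi^{-1}$ has divergence $2\pi\Phi_*(\xi^r)$, and $|E|^2d^2z$ pulls back to at most $(1+C\delta)|\nabla u^r|^2d^2z$. The measures $\Phi_*(\delta_{z_j}*\theta_r)$ and $\delta_{\Phi(z_j)}*\theta_r$ are the images of one measure under $\Phi$ and under a rotation. These two maps preserve moduli and differ by $\OO(r\delta_j)$ on its support. Integrating along circles, we write the difference of the two measures as the divergence of a field bounded by $C\delta_j/r$ and supported in $\D(\Phi(z_j),3r)$.

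Adding $2\pi$ times these fields to $E$ produces a field with divergence $2\pi(\Phi_*\xi)^r$. By the Cauchy--Schwarz inequality, its squared $L^2$ norm is at most $\int|\nabla u^r|^2+C\int\delta\,d\ee_\xi$. Among fields with a given divergence, the gradient field has the least norm. This proves the lemma.
\end{proof}

\begin{lem}[\textbf{A priori bounds}]\label{Lem_apriori}
Under \eqref{mu s}, we have
$$
W(\mu,0)\le W_m+CRL,\qquad W(\mu,s)\ge W(m\omega,s)-CRL,
$$
and the Gibbs measure of $W(\mu,s)$ satisfies $\E|\ee_{X-\mu}|\le Cm$.
\end{lem}

\begin{proof}
We first show that $W(m\omega,0)\le W_m+CRL$. Take a tame Gibbs configuration for $W_m$, dilate by $R$, and put $t=Rh(\cdot/R)$. By \eqref{Carleson}, $\int t\,dX\le CRL$. Smear the points with $t>5$, and sweep the fluid in $\{t>5\}$ onto the circle $\{t=5\}$. Smearing increases the energy by at most $CRL$, and sweeping decreases it. By \eqref{entropy} with $\chi=t$, discarding these points increases the entropy by at most $CRL$. Lemma~\ref{Lem_round} with $B=\{2\le t\le7\}$ gives the claim.

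Next let $\chi=2\log(1+m\min\{h_+,1\})$. Then
$$
\int_{\mathcal A}e^{-\chi}\,dA\le\frac Cm,\qquad|\nabla\chi|\le Cm,\qquad\int|\nabla\chi|^2\,d^2z\le Cm .
$$
By Green's formula, $\int\chi\,dX\le Cm+C(m|\ee_{X-\mu}|)^{1/2}$. By concavity, $\beta sRh\le\chi$ on $\mathcal A$. Applying \eqref{entropy} to $\chi-2\log m$ and using \eqref{e bound}, we obtain
$$
W(\mu,s)\ge\beta\,\E H(X-\mu)+2m\log m-2\,\E\int\chi\,dX-Cm\ge\gamma m\log m+c\,\E|\ee_{X-\mu}|-Cm .
$$
Thus $\E|\ee_{X-\mu}|\le Cm$ whenever $W(\mu,s)\le W_m+Cm$. In particular, this holds for $(m\omega,0)$.

Transporting $m\omega$ to $\mu$ by Lemma~\ref{Lem_transport}, with $\delta=CL/R$, gives $W(\mu,0)\le W_m+CRL$. Since $W(\mu,s)\le W(\mu,0)$, the bound on $\E|\ee_{X-\mu}|$ holds for all $(\mu,s)$. Transporting $\mu$ back to $m\omega$ gives the remaining inequality.
\end{proof}

\subsection{The dipole moment}

The bound $D\le CL$ in \eqref{Carleson} would produce an error of the same order as the term \eqref{A4}. We need the sharp constant.

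\begin{lem}[\textbf{Dipole moment of the wall}]\label{Lem_dipole}
Under the Gibbs measure of $W(m\omega,s)$, uniformly for $0\le s\le C\sqrt L$,
$$
\beta\,\E D(X)\le\gamma_+\log R+C\sqrt L .
$$
\end{lem}

\begin{proof}
Let $K_k=e^{-W(k\omega,s)}$ for $k=m-1,m$, and let $\E_k$ be the corresponding expectation. Let $\mathcal A'=\{b\in\mathcal A:1-|b|\ge20/m\}$. For $b\in\mathcal A'$ and a configuration $X$, put
$$
e_b(X)=1+\frac1m\int(1+P_b)\,d\ee_{X-|X|\omega}.
$$

\emph{Step 1: removing or inserting a particle.} The potential of $\delta_b-\omega_b$ equals $G(\cdot,b)$ in $\D$ and vanishes elsewhere. Hence, for $|X|=m-1$,
$$
H(X+\delta_b-m\omega)=H\big(X-(m\omega-\omega_b)\big)+G_X(b)+\frac12\log(1-|b|^2).
$$
Let $\Phi_b$ be the angular map that fixes $b$ and has $\varphi'=(m-P_b)/(m-1)$. It sends $m\omega-\omega_b$ to $(m-1)\omega$. Lemma~\ref{Lem_transport} applies to $\Phi_b$ and to its inverse with $\delta=C(1+P_b)/m$.

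The potential of $\delta_b*\theta_{1/m}-\omega_b$ has Dirichlet integral $\OO(\log(m(1-|b|)))$, while $\delta\le C/(m(1-|b|))$. So this potential contributes $\OO(1)$ to $\int\delta\,d\ee$. With $Z=\Phi_b(X)$, we conclude that
\begin{equation}\label{insert}
-Ce_b(X+\delta_b)\le H(X+\delta_b-m\omega)-H(Z-(m-1)\omega)-G_X(b)-\frac12\log(1-|b|^2)\le Ce_b(Z).
\end{equation}
The logarithm of the Jacobian of $X\mapsto Z$ is bounded by either error term. The map preserves $\mathcal A$ and the weight $e^{\beta sRh}$.

\emph{Step 2: the chemical potential.} Let $B=\{20/m\le1-|b|\le40/m\}$. We have
$$
G(z,b)=\frac12\log\Big(1+\frac{(1-|z|^2)(1-|b|^2)}{|z-b|^2}\Big).
$$
Since $\Phi_b$ is bi-Lipschitz, preserves moduli and fixes $b$, it follows that $G_X(b)\le CG_Z(b)$. The upper bound in \eqref{insert} thus gives
$$
mK_m\ge K_{m-1}\int_B(1-|b|^2)^{-\beta/2}\,\E_{m-1}\big[e^{-CG_Z(b)-Ce_b(Z)}\big]\,dA(b).
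$$
The average of $G(z,b)$ over $\arg b$ is $\min\{h(z),h(b)\}\le C/m$. The average of $\E_{m-1}e_b$ is bounded, by Lemma~\ref{Lem_apriori}. Jensen's inequality therefore yields $K_{m-1}/K_m\le Cm^\gamma$.

\emph{Step 3: an exponential moment.} For a configuration of $m$ points, let $G_j=\sum_{i\ne j}G(z_i,z_j)$. The lower bound in \eqref{insert} and Step 2 give
\begin{align}
\E_m\sum_{z_j\in\mathcal A'}h(z_j)\,e^{\beta G_j-Ce_{z_j}(X)}&\le\frac{K_{m-1}}{K_m}\int_{\mathcal A'}\frac{h(b)\,e^{\beta sRh(b)}}{(1-|b|^2)^{\beta/2}}\,dA(b)\notag\\
&\le e^{C\sqrt L}\,m^\gamma\int_{1/m}^{t_0/R}h^{\gamma-1}\,dh\le e^{C\sqrt L}R^{\gamma_+}.\label{exp moment}
\end{align}

\emph{Step 4: four classes of particles.} Let $T=\gamma_+\log R+C_1\sqrt L$ with $C_1$ large. We bound the contribution to $D$ of each class.

(a) The particles outside $\mathcal A'$ contribute $\OO(1)$.

(b) The particles in $\mathcal A'$ with $e_{z_j}\le\sqrt L$ and $\beta G_j>T$ contribute at most $1$ in expectation, by \eqref{exp moment}.

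(c) Consider the particles in $\mathcal A'$ with $e_{z_j}>\sqrt L$, and write $\ee=\ee_{X-m\omega}$. By \eqref{Carleson}, $\Lambda=\sum_{z_j\in\mathcal A'}h(z_j)\delta_{z_j}$ is a Carleson measure of norm $\OO(L)$. The weak-type form of Carleson's embedding theorem \cite[Section I.5]{Ga07} states that
$$
\Lambda\Big(\Big\{b:\int P_b\,d\ee>x\Big\}\Big)\le\frac{CL\,|\ee|}x\qquad(x>0).
$$
If $|\ee|\le m\sqrt L/3$, we use this with $x=m\sqrt L/3$. Otherwise we use $D\le CL$. In both cases these particles contribute at most $C\sqrt L\,|\ee|/m$, which has expectation $\OO(\sqrt L)$.

(d) Let $I$ index the particles with $\beta G_j\le T$, and put $v=\sum_{i\in I}\min\{G(\cdot,z_i),\sqrt L\}$. Then $v(0)=\sum_{i\in I}h(z_i)$. By the maximum principle, $v$ attains its maximum at a point $z$ with $G(z,z_j)=\sqrt L$ for some $j\in I$. We claim that
\begin{equation}\label{Harnack}
\min\{G(z,z_i),\sqrt L\}\le(1+C/\sqrt L)\,G(z_j,z_i)\qquad(i\ne j).
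\end{equation}
Put $a=e^{-\sqrt L}$ and $x=e^{-G(z_j,z_i)}$. If $x\le2a$, the claim is clear. Otherwise, the triangle inequality for the pseudo-hyperbolic distance $e^{-G}$ gives
$$
G(z,z_i)-G(z_j,z_i)\le\log\frac{1-ax}{1-a/x}\le\frac{2a(1-x^2)}x .
$$
The right-hand side is at most $1$ if $x\le\sqrt a$, and at most $4\sqrt a\log(1/x)$ if $x>\sqrt a$. This proves \eqref{Harnack}. Hence $v(0)\le\sqrt L+(1+C/\sqrt L)T/\beta\le T/\beta+C\sqrt L$.

Adding the four contributions completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_wall}]
We have $W(m\omega,0)\ge W_m$ and $\partial_sW(m\omega,s)=-\beta R\,\E D$. The proposition follows from Lemmas~\ref{Lem_apriori} and \ref{Lem_dipole}.
\end{proof}

\section{Gap probabilities}\label{Sec_gap}

\subsection{Straightening the wall}

Since $\lambda$ is positive and analytic, there is a conformal map $\phi$ of a neighbourhood of $\partial U$ that sends $\lambda|dz|$ to $\sigma(U)\,\omega$ and the outer side of $\partial U$ into $\D$. On $\partial U$ we have $|\phi'|=2\pi\lambda/\sigma(U)$. Put
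$$
\Gamma=R\,\partial U,\qquad\phi_R=R\,\phi(\cdot/R),\qquad t=R\log\frac R{|\phi_R|}.
$$
For $0<y<cR$, the function $t$ is harmonic, $t\asymp y$ and $|\nabla t|\asymp1$. Further out we set $t=+\infty$.

Images under $\phi_R$ are marked by a prime. In $\D(0,R)$ we keep the notation $t$ and $\omega$, and $\Bal$ denotes balayage onto the boundary circle. Define
$$
\mathsf W(m)=\gamma m\log\frac mR+\mathsf wm,\qquad\Theta=\gamma\int\log|\phi_R'|\,d\lambda_R ,
$$
where $\phi_R'$ is the derivative. By \eqref{dilation} and Lemma~\ref{Lem_Wm}, Proposition~\ref{Prop_wall} holds in $\D(0,R)$ with $\mathsf W(m)$ in place of $W_m$ and with the weight $e^{\beta st}$. Note that
\begin{equation}\label{W shift}
\mathsf W(m)=\mathsf W(M)+\gamma(m-M)\log R+\OO(RL)\qquad\text{if }|m-M|\le CRL .
\end{equation}

\begin{lem}[\textbf{Conformal change of variables}]\label{Lem_conformal}
Let $\xi=X-\lambda_R+\mu$ be a random charge supported in $\{y\le L\}\setminus RU$, where $\mu$ has variation $\OO(RL)$. If $\xi$ or $\xi'$ is tame, then $\FF(\xi)=\FF(\xi')+\Theta+\OO(RL)$.
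\end{lem}

\begin{proof}
The kernel $k(z,w)=\log|(\phi_R(z)-\phi_R(w))/(z-w)|$ is a fixed smooth function of $(z/R,w/R)$. Using \eqref{tame} in each variable, on whichever side is tame, we get $\iint k\,d\xi\,d\xi=\OO(L^2)$. Hence
$$
H(\xi')=H(\xi)+\frac12\int\log|\phi_R'|\,dX+\OO(L^2),\qquad\Ent(X')=\Ent(X)-2\,\E\int\log|\phi_R'|\,dX .
$$
By \eqref{tame} again, $\int\log|\phi_R'|\,d(X-\lambda_R)=\OO(RL)$.
\end{proof}

Near $\Gamma$ we use normal coordinates $(p,y)$ with $p\in\Gamma$, and we write $\rho_p=\rho(p/R)$. For $0<y\le L$, the Jacobian of these coordinates is $1+\OO(L/R)$, and the density of $\nu_0$ is $\rho_p+\OO(L/R)$. Define
$$
\kappa=a_\beta^2L=\frac{(-\gamma)_+}\beta\log R,\qquad d(p)=\sqrt{\kappa/\rho_p},\qquad\mathsf C=\frac1{3\pi}\int_\Gamma\rho_p^2\,d(p)^3\,|dp| .
$$
The free energy of the wall and the depleted layer will be
\begin{align}
\mathsf S&:=\Theta+\mathsf W(M)-2\beta\,\mathsf C\notag\\
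&=\frac\gamma2\sigma(U)\,n\log n+n\Big(\mathsf w\,\sigma(U)+\gamma\int_{\partial U}\lambda\log(2\pi\lambda)\,|dz|\Big)-A_4RL^{3/2},\label{def S}
\end{align}
where $A_4$ is given by \eqref{A4} whether or not $\rho$ is constant.

\subsection{Analysis of the conditioned gas}

\begin{prop}[\textbf{Upper bound for $F_1$}]\label{Prop_upper}
For every outer patch $\xi_o$, we have $F_1\le\FF(\xi_o)+\mathsf S+CRL$.
\end{prop}

\begin{proof}
Let $\varpi$ be the restriction of $\nu_0$ to $\{0<y<d(p)+d_0\}$. We choose $d_0=\OO(1)$ so that $m=M+|\varpi|$ is an integer and $\{0\le t\le10\}\subset\{y<d_0-2\}$. The measure $\mu=M\omega+\Bal\varpi'$ satisfies \eqref{mu s}. Let $X'$ be a tame Gibbs configuration for $W(\mu,0)$ with $t_0=10$, independent of $\xi_o$. Put $X=\phi_R^{-1}(X')$ and $\xi_w=X-\lambda_R-\varpi$. Then
$$
\xi_w'=(X'-\mu)+(\Bal\varpi'-\varpi').
$$
The second bracket has potential $-\mathsf G$, where $\mathsf G$ is the Green potential of $\varpi'$. Comparison with a radial measure gives $0\le\mathsf G\le CL$. Hence $\xi_w'$ is tame, and $H(\xi_w')\le H(X'-\mu)+\EE(\mathsf G)$.

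Write $\EE(\mathsf G)=\int\mathsf G\,d\varpi'-\EE(\mathsf G)$ and pull back by $\phi_R$. On each normal to $\Gamma$, we use that a function $q$ with $q(0)=0$ satisfies
$$
\int_0^l\Big(\frac{\rho_p}\pi q-\frac{(\partial_yq)^2}{4\pi}\Big)dy=\int_0^l\Big(\frac{\rho_p}\pi(l-y)\,\partial_yq-\frac{(\partial_yq)^2}{4\pi}\Big)dy\le\frac{\rho_p^2\,l^3}{3\pi}.
$$
With $l=d(p)+d_0$, this gives $\EE(\mathsf G)\le\mathsf C+CRL$.

Since $|\varpi|=\frac1\pi\int_\Gamma\rho_p\,d(p)\,|dp|+\OO(R)$, formula \eqref{W shift} gives $\mathsf W(m)=\mathsf W(M)-3\beta\,\mathsf C+\OO(RL)$ for every $\beta$. By Proposition~\ref{Prop_wall} and Lemma~\ref{Lem_conformal}, $\FF(\xi_w)\le\mathsf S+CRL$.

Finally, $\FF(\xi_w+\xi_o)=\FF(\xi_w)+\FF(\xi_o)$. The charge $\xi_w+\xi_o$ consists of points and fluid on the background $\nu_1$. The fluid is that of $\xi_o$ together with the restriction of $\nu_0$ to $\{d(p)+d_0\le y\le L\}$. Lemma~\ref{Lem_round} with $T=CRL$ completes the proof.
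\end{proof}

For the lower bound, let $X$ be any random configuration outside $RU$ such that $X-\nu_1$ is tame. Fix a constant $t_1\ge10$ such that the $2$-neighbourhood of $\{t\ge t_1-1\}$ lies in $\{t\ge3\}$. Fix $y_1$ such that $\{0\le t\le t_1\}\subset\{y<y_1\}$. Split
$$
X=X_w+X_b+X_o,\qquad X_w=X|_{\{t\le t_1-1\}},\qquad X_o=X|_{\Omega_{4L}} .
$$
Applying \eqref{tame} to a cutoff depending on $y$ gives $|X_b|\le CRL$. Let $\varrho_0=X_b*\theta_1$. The charge $\xi=X_w+X_o+\varrho_0-\nu_1$ is tame.

Let $u=g*\xi^\eps$. Let $\widehat u$ be obtained from $u$ by bounded harmonic extension into $\{t>t_1\}$, and put $v=u-\widehat u$. Both $\widehat u$ and $v$ are $\OO(L)$. We will compare $v$ with the potential of an ideal depleted layer,
$$
\Psi=\rho_p\big(d(p)-(y-y_1)_+\big)_+^2 .
$$
We extend $\Psi$ by $\kappa$ to $RU$ and by $0$ far from $\Gamma$. Thus $\Psi=\kappa$ on $\{y\le y_1\}$.

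\begin{prop}[\textbf{Lower bound for $F_1$}]\label{Prop_lower}
There is an outer patch $\xi_o$ such that
$$
\FF(X-\nu_1)\ge\FF(\xi_o)+\mathsf S+\beta\,\E\,\EE_{\Omega^c}(v-\Psi)-CRL .
$$
\end{prop}

\begin{proof}
\emph{Step 1: decoupling.} Up to a constant, $\widehat u$ is the potential $g*\xi_w^\eps$ of the tame charge
$$
\xi_w=X_w-\lambda_R+(\varrho_0-\nu_0)|_{\{0<t<t_1\}}+\frac1{2\pi}\,\partial_{\mathrm n}v\,|dz|\Big|_{\{t=t_1\}},
$$
where the normal points into $\{t>t_1\}$. We have $\EE(u)=\EE(\widehat u)+\EE(v)$. Let $\xi_o$ be the patch obtained by applying Lemma~\ref{Lem_cut} to $v$ on $\Omega$. By \eqref{Onsager}, \eqref{entropy} and \eqref{tame},
\begin{equation}\label{decouple}
\FF(X-\nu_1)\ge\FF(\xi_o)+\FF(\xi_w)+\beta\,\E\,\EE_{\Omega^c}(v)-CRL .
\end{equation}

\emph{Step 2: the field at the wall.} On $\{t_1<t<t_1+\sqrt L\}$ we have $\Delta v\le C$ and $v\ge-CL$, and $v=0$ on $\{t=t_1\}$. By the maximum principle,
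$$
v\ge C_2(t-t_1)^2-C_3\sqrt L\,(t-t_1)
$$
there, for suitable constants. Hence $\partial_{\mathrm n}v\ge-s|\nabla t|$ whenever $s\ge C_3\sqrt L$. We can therefore write
$$
\xi_w=X_w+\varrho-\lambda_R-\varpi,\qquad\varpi=\nu_0|_{\{0<t<t_1\}}+\frac s{2\pi}|\nabla t|\,|dz|\Big|_{\{t=t_1\}},
$$
with $\varrho\ge0$ supported in $\{3\le t\le t_1\}$. We choose a deterministic $s=C_3\sqrt L+\OO(1)$ such that
$$
m=M+|\varpi|=M+sR+\OO(R)
$$
is an integer. By \eqref{tame}, the restriction of $X_w+\varrho$ to $\{t\ge1\}$ has mass $\OO(L)$ in every unit square.

Let $\mu=M\omega+\Bal\varpi'$, which satisfies \eqref{mu s}. The Green potential of $\varpi'$ is at most $s_1t$, where $s_1=s+C$. Hence
$$
H(\xi_w')\ge H(X_w'+\varrho'-\mu)-s_1\int t\,d(X_w'+\varrho').
$$
Round $\varrho'$ to a configuration $Y$ by Lemma~\ref{Lem_round}, with $B=\{1\le t\le t_1+2\}$ and $T=CRL$. Since $t$ is harmonic, $\E\int t\,dY=\E\int t\,d\varrho'$. Lemma~\ref{Lem_conformal} now gives
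\begin{equation}\label{wall reduced}
\FF(\xi_w)\ge\Theta+\beta\,\E\Big[H(X_w'+Y-\mu)-s_1\int t\,d(X_w'+Y)\Big]+\Ent(X_w',Y)-CRL .
\end{equation}

\emph{Step 3: the cost of the wall.} We show that
\begin{equation}\label{wall lower}
\FF(\xi_w)\ge\Theta+\mathsf W(M)-\beta\kappa\,\E(|X_w|-M)-CRL .
\end{equation}
Below, Proposition~\ref{Prop_wall} is used with $t_0=t_1+2$.

Suppose that $\beta\le4$, so that $\kappa=0$. We have $\Ent(X_w',Y)\ge\Ent(X_w'+Y)-CRL$. Applying Proposition~\ref{Prop_wall} to $X_w'+Y$ gives
$$
\FF(\xi_w)\ge\Theta+\mathsf W(m)-\gamma s_1R\log R-CRL .
$$
Since $m-M=s_1R+\OO(R)$, this is \eqref{wall lower}, by \eqref{W shift}.

Suppose that $\beta>4$. Green potentials are non-negative, so
$$
H(X_w'+Y-\mu)\ge H\big(X_w'-(\mu-\Bal Y)\big)+H(Y-\Bal Y).
$$
The last term is the sum of the Green function over pairs of points of $Y$, plus a bounded self-energy for each point. The set $B$ is covered by $\OO(R)$ sets on each of which the Green function is at least $c$. Therefore
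$$
H(Y-\Bal Y)-s_1\int t\,dY\ge\frac{c|Y|^2}R-C\sqrt L\,|Y|\ge-CRL .
$$
By \eqref{entropy}, $\Ent(X_w',Y)\ge\E\Ent(X_w'\mid Y)-CR$. Since $Y$ has $\OO(L)$ points in each unit square, $\Bal Y\le CRL\,\omega$. Thus, given $Y$, the measure $\mu-\Bal Y$ is deterministic and satisfies \eqref{mu s}, with mass $|X_w|=M+\OO(RL)$. Applying Proposition~\ref{Prop_wall} conditionally on $Y$, with $\gamma_+=0$, we get
$$
\FF(\xi_w)\ge\Theta+\E\,\mathsf W(|X_w|)-CRL .
$$
By \eqref{W shift}, this is again \eqref{wall lower}.

\emph{Step 4: completing the square.} The function $\Psi$ is supported in $\Omega^c$ and is constant on the support of the neutral measure $\xi_w^\eps$. Hence $\int\nabla\widehat u\cdot\nabla\Psi=0$, and
$$
\frac1{2\pi}\int\nabla v\cdot\nabla\Psi\,d^2z=\int\Psi\,d\xi^\eps\ge\kappa(|X_w|-M)-\int_{\{y>0\}}\Psi\,d\nu_0 .
$$
In normal coordinates, both $\int_{\{y>0\}}\Psi\,d\nu_0$ and $\EE(\Psi)$ are seen to equal $\mathsf C+\OO(RL)$. Therefore
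$$
\EE_{\Omega^c}(v)\ge\EE_{\Omega^c}(v-\Psi)+\kappa(|X_w|-M)-2\,\mathsf C-CRL .
$$
Insert this and \eqref{wall lower} into \eqref{decouple}. The terms containing $|X_w|$ cancel, and the proposition follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{Thm_general} and \ref{Thm_flat}]
Apply Proposition~\ref{Prop_lower} to a tame Gibbs configuration for $F_1$. Using the resulting outer patch in Proposition~\ref{Prop_F0} gives $F_1-F_0\ge\mathsf S-\mathsf B-CT$. Using the outer patch produced by Proposition~\ref{Prop_F0} in Proposition~\ref{Prop_upper} gives $F_1-F_0\le\mathsf S-\mathsf B+CT$. By Lemma~\ref{Lem_finite} and \eqref{def S},
$$
\log\PPP_n(U)=A_1n^2+A_2\,n\log n+A_3n+A_4RL^{3/2}+\OO(T).
$$
Here $T=\sqrt n\log n$ if $\rho$ is constant near $\overline U$, and $T=n^{3/4}\log n$ in general.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_layer}]
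Let $X$ be a tame Gibbs configuration of the conditioned gas. By Lemma~\ref{Lem_tame}, it suffices to prove the estimate for $X$. By Lemma~\ref{Lem_finite}, $\FF(X-\nu_1)\le F_1+CL$. Propositions~\ref{Prop_lower} and \ref{Prop_upper}, used with the same outer patch, then give
$$
\E\,\EE_{\Omega^c}(v-\Psi)\le CRL .
$$
Let $\widetilde\chi=\chi(p/R,y/\sqrt L)$. Its second derivatives are $\OO(1/L)$, and $|X_b|\le CRL$. So $\int\widetilde\chi\,dX=\int\widetilde\chi\,d\varrho_0+\OO(R)$. On the support of $\widetilde\chi$ we have $-\Delta v=2\pi(\varrho_0-\nu_0)$, and hence
$$
\int\widetilde\chi\,d(\varrho_0-\nu_0)=\frac1{2\pi}\int\nabla\widetilde\chi\cdot\nabla\Psi\,d^2z+\frac1{2\pi}\int\nabla\widetilde\chi\cdot\nabla(v-\Psi)\,d^2z .
$$
Integrating by parts in $y$ shows that the first term is $-\int_{\{y<d(p)\}}\widetilde\chi\,d\nu_0+\OO(R)$. Since $\int|\nabla\widetilde\chi|^2\le CR/\sqrt L$, the second term has expected absolute value $\OO(RL^{1/4})$. Thus
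$$
\E\Big|\int\widetilde\chi\,dX-\int_{\{y>d(p)\}}\widetilde\chi\,d\nu_0\Big|\le CRL^{1/4}.
$$
Dividing by $R\sqrt L$ and passing to normal coordinates completes the proof.
\end{proof}

\end{document}
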